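# Fluctuating hydrodynamics for energy conserving coupled maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattices of chaotic maps that exchange a conserved energy, in any dimension, at positive energy density and at fixed coupling. We prove that the energy fluctuations far from equilibrium converge to the Gaussian field of fluctuating hydrodynamics. We also show that, almost surely, the energy profile solves a nonlinear heat equation and the current obeys Fourier's law. The exchange rule is a small perturbation of a linear one. No gradient condition, reversibility or knowledge of invariant measures is needed.

## 1. The results

A system whose only conserved quantity is the energy should obey two macroscopic laws. First, the energy profile should solve a nonlinear heat equation, with the current given by Fourier's law. Second, the deviations from that profile should solve the linearized equation driven by a conservative white noise, even far from equilibrium. The second law is known as fluctuating hydrodynamics [17].

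Bricmont and Kupiainen proposed coupled map lattices with a conserved energy as a deterministic setting for such questions (see also [11]). In [2] they proved almost sure diffusion for walks in weakly random mixing environments, which is the linear case. In [3] they treated nonlinear maps in $d\ge2$, for initial data of small *total* energy. The density then tends to zero and the limit equation is linear. At positive density the nonlinearity survives. Moreover, the linearized dynamics becomes a walk whose environment contains the conserved field itself, so exponential mixing of that environment is no longer available.

Canestrari, Liverani and Olla [4] derived a linear heat equation for the mean energy of a harmonic chain with a chaotic forcing whose speed diverges with the size of the system. For stochastic dynamics, Varadhan's non-gradient method [18] gives nonlinear heat equations when the invariant measures are known. Fluctuations out of equilibrium have been obtained for one-dimensional Ginzburg–Landau models [5] and for exclusion processes of gradient type in $d\le3$ [10, 13]. Equilibrium fluctuations of some stochastic coupled map lattices are treated in [9].

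We prove both laws, in every dimension, for a class of systems of the type introduced in [3]. To our knowledge, nonequilibrium fluctuations around a nonlinear heat equation have not previously been derived from a deterministic dynamics.

The energies are $u(x)\in[0,1]$, $x\in\mathbb Z^d$, $d\geq 1$, and we write $\mathcal X=[0,1]^{\mathbb Z^d}$. Let $\nabla_if(x)=f(x+e_i)-f(x)$ and $\operatorname{div}b(x)=\sum_i(b_i(x)-b_i(x-e_i))$. Fix $0<\kappa<1/(2d)$. The dynamics is
$$u_{t+1}=u_t-\operatorname{div}J_t,\qquad J_{t,i}(x)=-\kappa\nabla_iu_t(x)-w_{t,x,i}\big(u_t(x),u_t(x+e_i)\big).\tag{1.1}$$

The chaotic variables enter through their symbolic coding. This is a field $\omega\in\mathcal S^{\mathbb Z^{1+d}}$, with $\mathcal S$ finite and with a translation invariant law $\mathbb P$. The function $w_{t,x,i}$ is $w_i(\omega;\cdot,\cdot)$ evaluated at the translate of $\omega$ by $(t,x)$. Let $\mathcal F_V$ be generated by the symbols in $V\subset\mathbb Z^{1+d}$, and $\mathcal F_t$ by those at times $<t$. Distances on the lattice are in the maximum norm. Put $k=2(d+3)10^5$. We assume the following, for some $C_0,\lambda>0$.

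**A.1.** *Mixing.* For every set $V$, site $z$, finite set $Z$ and $\mathcal F_Z$-measurable $f$ with $|f|\le1$, almost surely
$$\big|\mathbb E[f|\mathcal F_{V\cup\{z\}}]-\mathbb E[f|\mathcal F_V]\big|\le C_0|Z|e^{-\lambda\operatorname{dist}(z,Z)}.$$

**A.2.** *Locality.* If $\omega$ and $\omega'$ agree within distance $r$ of the origin, then $\|w(\omega)-w(\omega')\|_{C^{k+1}([0,1]^2)}\le C_0e^{-\lambda r}$.

**A.3.** *Reflection symmetry.* The fields of functions $w_{t,x,i}(a,b)$ and $-w_{t,-x-e_i,i}(b,a)$ have the same law.

**A.4.** *Weak perturbation.* For all $\omega$, $\|w(\omega)\|_{C^{k+1}}\le\epsilon$ and $w(\omega;0,0)=w(\omega;1,1)=0$.

For small $\epsilon$ the dynamics preserves $\mathcal X$ (Section 2). Let $\rho_0:\mathbb R^d\to[0,1]$ be smooth with bounded derivatives. For $L\in\mathbb N$ we start from $u_0(x)=\rho_0(x/L)$.

**Theorem 1.** *There is $\epsilon_0=\epsilon_0(d,\kappa,C_0,\lambda)>0$ such that the following holds under A.1–A.4 with $\epsilon\le\epsilon_0$. There is a matrix valued $K\in C^{10}([0,1])$, independent of $\rho_0$, with $|K-\kappa I|\le\kappa/2$. Let $\rho$ be the bounded classical solution of*
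$$\partial_t\rho=\nabla\cdot(K(\rho)\nabla\rho),\qquad\rho(0)=\rho_0.\tag{1.2}$$
*Then, almost surely, for all $t\ge0$ and $\varphi\in C_c^\infty(\mathbb R^d)$,*
$$L^{-d}\sum_x\varphi(x/L)\,u_{\lfloor L^2t\rfloor}(x)\longrightarrow\int\varphi\,\rho(t)\,dx,\tag{1.3}$$
*and for all vector fields $\varphi\in C_c^\infty((0,\infty)\times\mathbb R^d)$,*
$$L^{-d-2}\sum_{t,x}\varphi(t/L^2,x/L)\cdot LJ_t(x)\longrightarrow-\iint\varphi\cdot K(\rho)\nabla\rho\,dx\,dt.\tag{1.4}$$

Our main result concerns the fluctuation field
$$\xi_L(t,\varphi)=L^{-d/2}\sum_x\varphi(x/L)\big(u_{\lfloor L^2t\rfloor}(x)-\mathbb E\,u_{\lfloor L^2t\rfloor}(x)\big),\qquad\varphi\in C_c^\infty(\mathbb R^d).$$
Let $\psi^{t,\varphi}$ be the bounded solution of the backward equation
$$\partial_s\psi+\sum_{i,j}K_{ij}(\rho)\,\partial_i\partial_j\psi=0\quad(s<t),\qquad\psi(t)=\varphi.\tag{1.5}$$

**Theorem 2.** *Under the same assumptions there is a continuous function $Q$ on $[0,1]$, independent of $\rho_0$, with values in the nonnegative matrices, such that the finite dimensional distributions of $\xi_L$ converge to those of the centered Gaussian field with covariance*
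$$\mathbb E\,\xi(t,\varphi)\xi(t',\varphi')=\int_0^{t\wedge t'}ds\int\nabla\psi^{t,\varphi}\cdot Q(\rho)\nabla\psi^{t',\varphi'}dx.$$
*Equivalently, with $\dot{\mathcal W}$ a vector valued space time white noise,*
$$\partial_t\xi=\sum_{i,j}\partial_i\partial_j\big(K_{ij}(\rho)\xi\big)+\nabla\cdot\big(Q(\rho)^{1/2}\dot{\mathcal W}\big),\qquad\xi(0)=0.$$

**Remark 1.** The parameter $\epsilon$ does not depend on $L$, and $\rho_0$ need not be close to a constant. The proof also identifies the noise: see the $L^2$ representation (7.5).

**Remark 2.** $K$ and $Q$ are constructed as uniform limits of continuous functions of $w$, so they depend continuously on $w$ within our class. For $w(a,b)=f(b)-f(a)$ one has $K=(\kappa+f')I$. Thus (1.2) is nonlinear for a nonempty open set of couplings.

Next let $w_{t,x,i}=\pm\epsilon'(a+b-2ab)$, with independent fair signs and $\epsilon'$ small. Then the variable $M_z^\nu$ of Section 7 is the value of $w$ at $z$ along a solution started from a constant, and $\operatorname{Var}u_t(x)\le C\epsilon'^2$. Hence $Q$ is positive definite on $[1/4,3/4]$, for this coupling and for nearby ones.

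**Remark 3.** As in [3], the result is perturbative and the energies do not act back on the chaotic variables. We also require bounded energies. Hamiltonian systems are not covered.

**Example 1.** Put a doubling map $\vartheta_{t+1}(x)=2\vartheta_t(x)\bmod1$ at each site, and let
$$w_{t,x,i}(a,b)=w\big(a,b,\vartheta_t(x),\vartheta_t(x+e_i)\big).$$
Here $w$ is any function that is small in $C^{k+2}$, vanishes for $a=b\in\{0,1\}$, and satisfies $w(a,b,\vartheta,\vartheta')=-w(b,a,\vartheta',\vartheta)$. This is a smooth deterministic dynamical system. Under the product Lebesgue measure the binary digits of the $\vartheta_0(x)$ are independent, and A.1–A.4 hold. Theorem 1 thus holds for almost every $\vartheta_0$, and the only randomness in Theorem 2 is that of $\vartheta_0$.

**Example 2.** By Dobrushin's comparison theorem [8, Chapter 8], A.1 holds for Gibbs states satisfying Dobrushin's condition with an exponential weight. An instance is the high temperature Ising model on $\mathbb Z^{1+d}$. If the chaotic variables are coupled to each other, their SRB measure is coded by a Gibbs state [3], and the theorems apply whenever that state satisfies A.1.

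## 2. The Renormalization group

As in [2, 3], we follow the dynamics over longer and longer times. Put $T=1+\kappa\operatorname{div}\nabla$ and $W_t(u)_i(x)=w_{t,x,i}(u(x),u(x+e_i))$, so that $u_{t+1}=Tu_t+\operatorname{div}W_t(u_t)$. The kernel $T$ is that of a lazy simple random walk, and it satisfies the standard bounds
$$|\nabla^aT^t(x)|\le Ct^{-(d+a)/2}e^{-c|x|/\sqrt t},\qquad t\ge1,\ a\le4.\tag{2.1}$$

Let $S_{s,t}u$ be the solution at time $s+t$ that starts from $u$ at time $s$. The *renormalized current* is
$$B_{s,t}(u)=\sum_{r=0}^{t-1}T^{t-1-r}W_{s+r}(S_{s,r}u).$$
It satisfies
$$S_{s,t}u=T^tu+\operatorname{div}B_{s,t}(u),\qquad B_{s,t+t'}(u)=T^{t'}B_{s,t}(u)+B_{s+t,t'}(S_{s,t}u).\tag{2.2}$$
We omit $s$ when it is zero and denote expectations by a bar. For a constant configuration $\rho$, the field $\bar B_t(\rho)$ is constant in space, and by A.3 it equals its opposite. Therefore
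$$\bar B_t(\rho)=0,\qquad\bar S_t\rho=\rho.\tag{2.3}$$
Also $B_t(0)=0$, by A.4.

Let $D$ be the derivative in the initial configuration. Define the kernels
$$G=DS_{s,t},\qquad H=DB_{s,t},\qquad F=T^t+H\operatorname{div}.$$
Then $G\operatorname{div}=\operatorname{div}F$, so $F$ propagates perturbations written as currents. If primes refer to a following interval of length $t'$, the three kernels for the union of the two intervals are
$$G'G,\qquad T^{t'}H+H'G,\qquad F'F.\tag{2.4}$$

The constants $\sigma,\tau,\eta,P,q,\delta,\Lambda,n_*$ are fixed below. Let
$$h_t(x)=t^{-d/2}(1+|x|/\sqrt t)^{-q},\qquad h_0=h_1,\qquad g_n=\lceil\Lambda\log n\rceil.$$
Note that $h_t*h_{t'}\le Ch_{t+t'}$.

We say that $(I_n)$ holds if, for all $s$, $1\le t\le n$, $u\in\mathcal X$ and $x,y$,
$$\begin{aligned}\|G(x,y)\|_P&\le n^\sigma h_t(x-y),&\quad\|H(x,y)\|_P&\le n^\sigma t^{1/2}h_t(x-y),\\ \|F(x,y)\|_P&\le n^\sigma h_t(x-y),&\quad\|(G\operatorname{div})(x,y)\|_P&\le n^{2\sigma}t^{-1/2}h_t(x-y),\end{aligned}\tag{2.5}$$
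and, for $2\le j\le k$ and directions with $\|v_i\|_\infty\le1$,
$$\|D^jS_{s,t}[v_1,\dots,v_j](x)\|_{P/j}+n^{-1/2}\|D^jB_{s,t}[v_1,\dots,v_j](x)\|_{P/j}\le n^{\tau(2j-3)}.\tag{2.6}$$
Here $\|\cdot\|_p$ is the $L^p$ norm *conditional on* $\mathcal F_{s+g_n}$, and the bounds are almost sure.

**Proposition 1.** *For small $\epsilon$, $(I_n)$ holds for all $n\ge n_*$.*

The conductivity is read off from the response to a linear profile. For $m$ a power of two let $R_m=m^{1/2+\eta}$, and define a matrix function $A_m$ by
$$A_m(0)=0,\qquad A_m'(\rho)_{ij}=\frac1m\sum_{|y|\le R_m}\bar H_m(\rho)_i(0,y)\,y_j.\tag{2.7}$$
We write $(\nabla A(u))_i=\sum_j\nabla_jA_{ij}(u)$.

**Proposition 2.** *There is $A_\infty$ with $|A_\infty'|\le\delta$ and $\|A_m'-A_\infty'\|_{C^{10}}\le Cm^{-1/10}$.*

The conductivity in the theorems is $K=\kappa I+A_\infty'$.

The induction runs as follows. The bounds (2.5) imply that $B$ concentrates. This gives an approximate Fourier law for every initial configuration. By interpolation with the $k$-th derivative, that law may be differentiated in the initial configuration. Parabolic regularity for the differentiated equation then yields better bounds on a larger scale.

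Several ingredients have known origins. The transfer of regularity from an effective equation goes back to [1]. The use of Green function gradients to bound fluctuations goes back to [15]. Letting high derivatives grow and interpolating is the Nash–Moser device.

**Remark on the choice of constants.** Put
$$\theta=10^{-3},\qquad\tau=10^{-5},\qquad\sigma=\theta\tau/(100k).$$
Each proof has a current scale $N$, sometimes called $n$ or $m$. We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CN^{a\eta}Y$, where $a$ depends only on $d$, and $C$ is independent of the scale, of $n_*$ and of $\epsilon$. In particular, powers of $\log N$ are $O(1)$.

We choose $\eta$ so small that $a\eta<\theta\sigma/10$ for the finitely many $a$ that occur. Then we set $P=k\lceil1/\eta\rceil$ and $q=d+100d/\eta$. Thus, for $t\le N$, the mass of $h_t$ outside radius $N^{1/2+\eta}$ is at most $CN^{-100d}$. Next we choose, in this order, $\delta\le\kappa/2$ as in Lemma 7, $\Lambda$ large, $n_*$ large and $\epsilon_0$ small.

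Three elementary facts will be used throughout.

(a) *Deterministic bounds.* For small $\epsilon$, the derivative of one step is a nearest neighbour matrix with nonnegative entries and column sums one. The configurations $0$ and $1$ are fixed, so $\mathcal X$ is invariant. The kernel $G$ is also nonnegative with column sums one, and all kernels vanish for $|x-y|>t+1$.

By Duhamel's formula and induction on the order, the derivatives of $S_t$ and $B_t$ up to order $k+1$ are bounded by $Ct^a$. Those up to order $k$ are Lipschitz in the functions $w_{r,x,i}$, with constant $Ct^a$. All this holds for any array of functions obeying A.4.

(b) *Localization.* Let $g=g_n$ with $n\ge\sqrt N$. In each $w_{r,x,i}$, replace the symbols farther than $g$ from $(r,x)$ by a fixed symbol. By A.2 and (a), for $t\le N$ this changes $S_t$, $B_t$ and their derivatives by at most $CN^ae^{-\lambda g}$. We call such errors *negligible*. By the choice of $\Lambda$ they are smaller than every power of $N$ that occurs below, including the values of $h_t$ on the supports of our kernels. We usually omit them.

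(c) *Random inputs.* Suppose that a configuration and some directions at time $s$ were produced by the dynamics, and its derivatives, during an earlier interval of length at most $N$. By (b), they are $\mathcal F_{s+g}$-measurable up to a negligible error. Bounds conditional on $\mathcal F_{s+g}$ that are uniform in deterministic inputs therefore apply to them. For instance, (2.5) and Minkowski's inequality give
$$\|Gv(x)\|_p\lesssim n^\sigma\sum_yh_t(x-y)\|v(y)\|_p,\qquad p\le P.$$
With (2.6) we use Hölder's inequality instead. A maximum over $N^a$ sites costs only a factor $O(1)$ in $L^p$ when $p\ge P/k$.

**Lemma 1.** *Let $\sqrt N\le n<N$ and assume $(I_n)$. Then (2.5) and (2.6) hold for $t\le n+1$, conditionally on $\mathcal F_{s+g_N}$, with $\lesssim$ in place of $\le$.*

*Proof.* For $t\le g_N$, all derivatives are $O(1)$ by (a), and $1/h_t=O(1)$ on the supports of the kernels. For larger $t$, split off the first $g_N$ steps. Apply $(I_n)$ and (c) to the remaining steps, conditionally on $\mathcal F_{s+g_N+g_n}$, and use (2.4) and the chain rule. $\square$

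## 3. The averaged dynamics

Order $\mathbb Z^{1+d}$ lexicographically, time first, and put
$$\Delta_zf=\mathbb E[f|\mathcal F_{\{z'\le z\}}]-\mathbb E[f|\mathcal F_{\{z'<z\}}].$$
These are mutually orthogonal projections in $L^2$. Adding sites one at a time in A.1, and using martingale convergence, we get for $V\subset V'$
$$\big|\mathbb E[f|\mathcal F_{V'}]-\mathbb E[f|\mathcal F_V]\big|\le C_0|Z|\sum_{z\in V'\setminus V}e^{-\lambda\operatorname{dist}(z,Z)}.$$
Apply this to the order intervals between the points of a large finite set. It follows that
$$f-\mathbb Ef=\sum_z\Delta_zf\tag{3.1}$$
for local $f$, and hence for all $f\in L^2$. The same inequality shows that $\mathbb P$ is mixing, so it is ergodic.

Let $X$ be a linear combination of values of $B_t$ or $S_t$, with $t\le n$, whose size and coefficients are polynomial in $n$. Let $g=g_n$. We denote by $X^z$ the same quantity computed with $w_{r,x,i}=0$ for $(r,x)$ within distance $2g$ of $z$. After localization, $X^z$ depends on polynomially many symbols, all at distance at least $g$ from $z$. By A.1, up to a negligible error,
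$$\Delta_zX=\Delta_z(X-X^z).\tag{3.2}$$
For the same reason, the sites farther than $2g$ from all currents entering $X$ give a negligible total contribution to (3.1).

For $z=(s,y)$ put $s'=s+2g+1$ and $b=B_{s'}-B^z_{s'}$ (if $s'\le0$, nothing is changed). Then $b=O(1)$, it is supported within distance $Cg$ of $y$, and $u_{s'}=u^z_{s'}+\operatorname{div}b$. By (2.2),
$$B_t-B_t^z=\int_0^1F_{s',t-s'}(u^z_{s'}+a\operatorname{div}b)\,b\,da,\qquad t\ge s'.\tag{3.3}$$
For $t<s'$ the left side obeys the same bounds as $b$.

**Lemma 2.** *Assume $(I_n)$, with $n\ge n_*$. For $t\le n$, $u\in\mathcal X$ and every $x$,*
$$\mathbb P\big(|B_t(u)(x)-\bar B_t(u)(x)|>n^{1/4+2\sigma}\,\big|\,\mathcal F_{3g_n}\big)\le e^{-n^\sigma}.$$

*Proof.* Condition (3.3) on $\mathcal F_{s'+g}$. Then (2.5) and (3.2) give the almost sure bound
$$|\Delta_zB_t(x)|\lesssim n^\sigma h_{(t-s)_+}(x-y).$$
Only the times $-2g\le s\le t+2g$ matter. The sites with $s<3g$ contribute $O(n^\sigma)$ to (3.1). For the others, the squares of these bounds sum to $O(n^{2\sigma}\sum_{r\le n}r^{-d/2})=O(n^{1/2+2\sigma})$. Azuma's inequality finishes the proof. $\square$

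**Lemma 3.** *Assume $(I_n)$. For $s,t\le n$ and $u\in\mathcal X$,*
$$\|B_t(u)(x)\|_P\lesssim n^\sigma t^{1/2},\qquad|\nabla\bar S_su|\lesssim n^{2\sigma}s^{-1/2},\tag{3.4}$$
$$\bar B_{s+t}(u)=T^t\bar B_s(u)+\bar B_t(\bar S_su)+O(n^{1/4+3\sigma}).\tag{3.5}$$

*Proof.* The first bound follows by integrating $H$ along the segment from $0$ to $u$. For the second, $\bar S_s$ commutes with translations, and $u(\cdot+e_i)-u$ is the divergence of a field bounded by one. So the bound on $G\operatorname{div}$ applies.

By Lemma 2 and (c), $\mathbb EB_{s,t}(u_s)=\mathbb E\bar B_t(u_s)+O(n^{1/4+2\sigma})$. Moreover $u_s-\bar S_su=\operatorname{div}(B_s-\bar B_s)$ and $\bar H\operatorname{div}=\bar F-T^t$. Hence replacing $u_s$ by $\bar S_su$ costs $O(n^\sigma n^{1/4+2\sigma})$. Now use (2.2). $\square$

By (2.6), $(I_m)$ implies
$$|A_m^{(j)}|\lesssim m^{\tau(2j-3)},\qquad2\le j\le k.\tag{3.6}$$

**Lemma 4.** *Assume $(I_m)$. Let $u\in\mathcal X$ satisfy $|\nabla u|\le\gamma$, where $\gamma\ge1/m$. With $\rho=u(x)$,*
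$$\bar B_m(u)(x)=\sum_{|y|\le R_m}\bar H_m(\rho)(0,y)\,(u(x+y)-\rho)+O(m^{3/2+\tau}\gamma^2).\tag{3.7}$$
*Moreover, for every $\ell\ge1$,*
$$\big|T^\ell\big(\bar B_m(u)-m\nabla A_m(u)\big)\big|\lesssim m^{3/2+\tau}\gamma(\gamma+\ell^{-1/2}).\tag{3.8}$$

*Proof.* Replace $u$ by $\rho$ at distances greater than $R_m$ from $x$. By (2.5) this costs $O(m^{-90})$. The new configuration is within $CR_m\gamma$ of the constant $\rho$. Taylor's formula, (2.3) and (2.6) give (3.7).

Put $a_y(\rho)=\int_0^\rho\bar H_m(\rho')(0,y)\,d\rho'$. By (2.6),
$$\sum_y|\bar H_m(\rho')(0,y)-\bar H_m(\rho)(0,y)|\lesssim m^{1/2+\tau}|\rho'-\rho|.$$
So, with the same error, the sum in (3.7) equals $\sum_{|y|\le R_m}[a_y(u(x+y))-a_y(u(x))]$.

The function $a_y(u)$ has gradient $O(\gamma m^{1/2+\sigma}h_m(y))$. After applying $T^\ell$, the term indexed by $y$ is therefore
$$y\cdot\nabla T^\ell a_y(u)(x)+O\big(|y|^2\ell^{-1/2}\gamma m^{1/2+\sigma}h_m(y)\big).$$
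Summing over $y$ and using (2.7) gives (3.8). $\square$

The next lemma is proved in Section 5, from Lemmas 3 and 4 only.

**Lemma 5.** *If $(I_m)$ and $(I_{2m})$ hold, with $m\ge n_*$, then $\sup|A_{2m}'-A_m'|\le m^{-1/9}$.*

At the first power of two above $n_*$ we have $|A_m'|\le\delta/2$ for small $\epsilon$. Since $n_*$ is large, Lemma 5 gives
$$|A_m'|\le\delta\tag{3.9}$$
whenever $(I_{n'})$ holds for $n_*\le n'\le m$.

We can now state Fourier's law on one scale. Given $n$, let $m$ be the power of two in $[n^{0.8},2n^{0.8})$, and put
$$\ell=2\lceil n^{0.94}\rceil,\qquad A=A_m,\qquad u^*=T^\ell u.\tag{3.10}$$
For the solution $u_r=S_ru$ and $n\le t\le2n$, define
$$f_t(u)=\sum_{r=n}^{t-1}T^{\ell+t-1-r}\big(W_r(u_r)-\nabla A(u_r^*)\big).\tag{3.11}$$
The terms containing $W$ sum to $T^\ell(B_t-T^{t-n}B_n)$.

**Proposition 3.** *Suppose $m\ge n_*$ and $(I_{n'})$ holds for $n_*\le n'\le2n$. For each $u\in\mathcal X$, $t$ and $x$,*
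$$n^{-1/2}|f_t(u)(x)|+|\operatorname{div}f_t(u)(x)|\le n^{-1/100}$$
*with probability at least $1-\exp(-n^{\sigma/2})$, conditionally on $\mathcal F_{3g_{2n}}$.*

*Proof.* By Lemma 2 we may assume that $|B_r-\bar B_r|\le(2n)^{1/4+2\sigma}$ for all $r\le2n$, at all sites within distance $5n$ of $x$.

Cut $[n,t)$ into intervals of length $m$, the last one possibly shorter. Let $[r]$ be the left end of the interval containing $r$. By (3.4), $\bar u_s=\bar S_su$ has gradient at most $\gamma=n^{-1/2+3\sigma}$ for $n\le s\le2n$. Write $f_t=f^{(1)}+f^{(2)}$, where $f^{(1)}$ is (3.11) with $A(u_r^*)$ replaced by $A(\bar u_{[r]})$.

We have $f^{(1)}=T^{\ell/2}e$, where
$$e=T^{\ell/2}(B_t-T^{t-n}B_n)-\sum_rT^{\ell/2+t-1-r}\nabla A(\bar u_{[r]}).$$
Replace $B$ by $\bar B$, telescope with (3.5), and apply (3.8) to each full interval. Within an interval the exponent of $T$ varies by at most $m$, which costs $O(\gamma m/\ell)$ for each $r$. The last interval is bounded by (3.4). Altogether,
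$$|e|\lesssim\frac nm\Big(n^{1/4+3\sigma}+m^{3/2+\tau}\gamma\ell^{-1/2}+\frac{m^2\gamma}{\ell}\Big)+n^\sigma m^{1/2}\lesssim n^{0.45+3\sigma}.$$
Thus $f^{(1)}=O(n^{0.45+3\sigma})$ and $\operatorname{div}f^{(1)}=O(n^{-0.02+3\sigma})$.

For $s=[r]$,
$$u_r^*-\bar u_s=(T^{\ell+r-s}-1)\bar u_s+\operatorname{div}T^\ell(B_r-T^{r-s}\bar B_s).$$
By Lemma 3 this is $O(\gamma\ell^{1/2}+n^\sigma(m/\ell)^{1/2})=O(n^{-0.03+3\sigma})$. By (2.1) and (3.9), $n^{-1/2}f^{(2)}$ and $\operatorname{div}f^{(2)}$ obey the same bound. $\square$

## 4. Proof of Proposition 1

For $\epsilon=0$ we have $G=F=T^t$, while $H$ and all higher derivatives vanish. By (2.1) and continuity, $(I_n)$ holds for $n_*\le n\le n_*^2$ when $\epsilon$ is small.

Let $N>n_*^2$ and assume $(I_{n'})$ for $n_*\le n'<N$. We start the dynamics at time $0$ and take norms conditionally on $\mathcal F_{g_N}$. Put
$$n=\lfloor N^{1-2\theta}\rfloor,\qquad N_0=\lfloor N^{1-\theta}\rfloor,\qquad N_1=\lfloor N^{1-\theta/2}\rfloor,\tag{4.1}$$
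and define $m,\ell,A,u^*$ as in (3.10).

We use the earlier bounds through Lemma 1. With $n'=N-1$ it gives $(I_N)$ with $\lesssim$ in place of $\le$. We call these the *a priori bounds*. With $n'=N_1$ it proves $(I_N)$ itself for $t\le N_1$. So fix $N_1<t\le N$, and put $t'=t-n$.

For $N_0\le r\le N$, cut $[N_0,r)$ into windows of length $n$, the last one possibly shorter. On a window beginning at time $s$, use (3.11) for the solution restarted from $u_{s-n}$ at time $s-n$. This gives the exact equations
$$T^\ell B_r=T^{\ell+r-N_0}B_{N_0}+\sum_{r'=N_0}^{r-1}T^{\ell+r-1-r'}\nabla A(u_{r'}^*)+\mathcal R_r,\tag{4.2}$$
$$u_r^*=T^{r-N_0}u_{N_0}^*+(\mathcal LA(u^*))_r+\operatorname{div}\mathcal R_r.\tag{4.3}$$
Here
$$(\mathcal La)_r=\sum_{r'=N_0}^{r-1}\operatorname{div}\nabla T^{\ell+r-1-r'}a_{r'},$$
and $\mathcal R_r$ is a sum of at most $CN^{2\theta}$ terms $f(u_{s-n})$, each propagated by $T$ from the end of its window to time $r$.

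We need two lemmas, which are proved at the end of this section.

**Lemma 6.** *Let $\Phi(u)$ be $n^{-1/2}f_r(u)(x)$ or $\operatorname{div}f_r(u)(x)$, with $n\le r\le2n$. For $1\le j\le k/2$ and $\|v_i\|_\infty\le1$,*
$$\|D^j\Phi[v_1,\dots,v_j]\|_{P/j}\lesssim n^{-1/200+2\tau j}.\tag{4.4}$$
*If $v$ is an input as in (c), with $\|v(\cdot)\|_P\le h_s(\cdot-y)$ and $N_0/2\le s\le N$, then*
$$\|D\Phi[v]\|_P\lesssim n^{-1/200+2\tau}h_s(x-y).\tag{4.5}$$

**Lemma 7.** *There is $\delta>0$, depending only on $d,\kappa,P,q$, with the following property. Let $p=P/j$ with $1\le j\le k$, and let $\varpi(r,x)$ be either $1$ or $r^{-3/4}h_r(x-y)$. Suppose that $U=\zeta+\mathcal L(aU)$ on $[N_0,t]\times\mathbb Z^d$, where $a$ is a random matrix field with $|a|\le\delta$. If $\|\zeta_r(x)\|_p\le\varpi(r,x)$, then $\|U_r(x)\|_p\lesssim\varpi(r,x)$.*

**First derivatives.** We treat two cases together:

- $\alpha=0$: $v_r=G_r\delta_y$, $b_r=H_r\delta_y$ and $\Gamma=1$.
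- $\alpha=1/2$: $v_r=G_r\operatorname{div}(e_i\delta_y)$, $b_r=F_r(e_i\delta_y)$ and $\Gamma=N_0^\sigma$.

Write $h_r$ for $h_r(\cdot-y)$. The a priori bounds and $(I_{N_0})$ give
$$\|v_r\|_P\lesssim N^{2\sigma}r^{-\alpha}h_r,\qquad\|b_{N_0}\|_P\lesssim N_0^{\sigma+1/2-\alpha}h_{N_0}.$$
Let $\mathcal R_r'$ be the derivative of $\mathcal R_r$ in the direction $v_0$. Since $N^{2\theta+2\sigma}n^{-1/200+2\tau}\le N^{-2\theta}$, (4.5) gives
$$n^{-1/2}\|\mathcal R_r'\|_P+\|\operatorname{div}\mathcal R_r'\|_P\lesssim N^{-2\theta}N_0^{-\alpha}h_r.\tag{4.6}$$
Differentiating (4.3), we obtain
$$v_r^*=T^{\ell+r-N_0}v_{N_0}+\mathcal L(A'(u^*)v^*)_r+\operatorname{div}\mathcal R_r'.\tag{4.7}$$

For $r\le2N_0$ the first term on the right is $O(N^{2\sigma}N_0^{-\alpha}h_r)$ in $L^P$. For $r\ge2N_0$ we use $v_{N_0}=1_{\alpha=0}T^{N_0}\delta_y+\operatorname{div}b_{N_0}$ and get
$$O\big((1_{\alpha=0}+N_0^{\sigma+1/2-\alpha}r^{-1/2})h_r\big).$$
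Since $t/N_0\ge N^{\theta/2}$, both of these bounds, and (4.6), are $O(\Gamma t^{-\alpha}(t/r)^{3/4}h_r)$ for $r\le t$. Lemma 7 and (3.9) now give
$$\|v_r^*\|_P\lesssim\Gamma t^{-\alpha}(t/r)^{3/4}h_r.$$
Insert this in the derivative of (4.2). As $\sum_{r<t'}(t'-r)^{-1/2}(t/r)^{3/4}\le Ct^{1/2}$, we find
$$\|T^\ell b_{t'}\|_P\lesssim\Gamma t^{1/2-\alpha}h_t.$$

The smoothing is removed during the last $n$ steps. For any $v$,
$$v=v^*+\operatorname{div}\beta,\qquad\beta=-\kappa\sum_{i<\ell}\nabla T^iv,\tag{4.8}$$
and the kernel of $v\mapsto\beta$ has $\ell^1$ norm at most $C\ell^{1/2}$. Apply (4.8) to $v_{t'}$, and use (2.4) with $(I_n)$ on $[t',t]$:
$$\begin{aligned}\|v_t\|_P&\lesssim\big(n^\sigma\Gamma+N^{4\sigma}(\ell/n)^{1/2}\big)t^{-\alpha}h_t\lesssim n^\sigma\Gamma t^{-\alpha}h_t,\\ \|b_t\|_P&\lesssim\big(\Gamma+N^{3\sigma}(n/t)^{1/2}\big)t^{1/2-\alpha}h_t\lesssim\Gamma t^{1/2-\alpha}h_t.\end{aligned}$$
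These are the four bounds (2.5) at scale $N$, each improved by a factor $N^{-\theta\sigma}$ or better. That factor absorbs the loss in $\lesssim$.

**Derivatives of order $2\le j\le k/2$.** A superscript $(j)$ on $u$ or $B$ denotes a $j$-th derivative in directions of norm at most one. Put $X_j=N^{\tau(2j-3)}$. If $j_1+\dots+j_i=j$, the a priori bounds and Hölder's inequality give
$$\Big\|\prod_{l=1}^iu_r^{(j_l)}\Big\|_{P/j}\lesssim N^{k\sigma+2\tau(j-i)}.\tag{4.9}$$
The same holds with each factor replaced by its maximum over the light cone.

Differentiate (4.3) $j$ times. Besides $\mathcal L(A'(u^*)u^{*(j)})$ there are three kinds of terms.

1. The initial term is $O(N_0^{\tau(2j-3)})$, by $(I_{N_0})$.
2. A term containing $A^{(i)}$ with $i\ge2$ is $O(n^{\tau(2i-3)}N^{k\sigma+2\tau(j-i)})$. This follows from (3.6) and (4.9), since the kernel of $\mathcal L$ has $\ell^1$ norm at most $C\log N$.
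3. The remainder is $O(N^{2\theta}n^{-1/200}N^{k\sigma+2\tau j})$, by (4.4) and (4.9).

Each of these is $O(N^{-\theta\tau}X_j)$ in $L^{P/j}$. Lemma 7 with $\varpi=1$, followed by (4.2), gives
$$\|u_{t'}^{*(j)}\|_{P/j}+N^{-1/2}\|T^\ell B_{t'}^{(j)}\|_{P/j}\lesssim N^{-\theta\tau}X_j.$$

Now differentiate $u_t=S_{t',n}u_{t'}$. By (4.8), the term linear in $u_{t'}^{(j)}$ is
$$O\big((N^{\sigma-\theta\tau}+N^{2\sigma}(\ell/n)^{1/2})X_j\big).$$
The terms containing $D^iS_{t',n}$ with $i\ge2$ obey the bound in item 2. In $B_t=T^nB_{t'}+B_{t',n}(u_{t'})$, the last term has $j$-th derivative
$$O(n^{1/2}N^{k\sigma+2\tau(j-1)})=O(N^{1/2-\theta/2}X_j).$$
So (2.6) holds with a gain $N^{\sigma-\theta\tau}$, which absorbs the loss in $\lesssim$.

**Derivatives of order $k/2<j\le k$.** Here the chain rule suffices. Put $M=N^{\tau/2}$, and cut $[0,t]$ into at most $2M$ blocks of length at most $m_1=\lceil N/M\rceil$. We claim that, at the ends of the blocks,
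$$\|u^{(j)}\|_{P/j}\lesssim Y_j:=MN^{(2j-1)\sigma}m_1^{\tau(2j-3)},\qquad2\le j\le k.\tag{4.10}$$

Argue by induction on $j$. Since $M\le m_1^\tau$, each derivative of order $j'<j$ is $O(N^{(2j'-1)\sigma}m_1^{\tau(2j'-2)})$. This includes $j'=1$. By Duhamel's formula, $u^{(j)}$ is a sum over blocks of terms
$$G\,D^iS_{\rm block}[u^{(j_1)},\dots,u^{(j_i)}],\qquad i\ge2,$$
where $G$ propagates from the end of the block. By the a priori bound on $G$ and $(I_{m_1})$, such a term is $O(N^{(1+2j-i)\sigma}m_1^{\tau(2j-3)})$. This proves (4.10).

Summing (2.2) over the blocks gives in the same way $\|B_t^{(j)}\|_{P/j}\lesssim MN^{1/2+\sigma}Y_j$. For $j>k/2$ we have $\tau(2j-3)\ge3$, so $Y_j\lesssim N^{2k\sigma}M^{-2}X_j$. Hence (2.6) holds with a gain $N^{(2k+1)\sigma-\tau/2}$. This proves $(I_N)$. $\square$

It remains to prove the two lemmas.

**Proof of Lemma 6.** We first note that
$$\|D^k\Phi[v_1,\dots,v_k]\|_{P/k}\lesssim n^{2\tau k}.$$
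This follows from $(I_{2n})$, (3.6) and the chain rule, as in (4.9). For $\operatorname{div}f_r$ one uses $\operatorname{div}(B_r-T^{r-n}B_n)=u_r-T^{r-n}u_n$.

Take $v=u'-u$ with $u'\in\mathcal X$, and put $\chi(a)=\Phi(u+av)$ for $a\in[0,1]$. A polynomial of degree less than $k$ is determined by $k$ values. So Taylor's formula gives, for $0<b\le1$,
$$|\chi^{(j)}(0)|\le Cb^{-j}\Big(\max_{0\le i<k}|\chi(ib/k)|+b^{k-1}\int_0^b|\chi^{(k)}|\Big).\tag{4.11}$$
Let $b$ range over the powers of $1/2$ in $[N^{-C},1]$, and put
$$Z=1+\max_b\,b^{-1}\int_0^b|\chi^{(k)}|.$$
There are at most $C\log N$ values of $b$, so $\|Z\|_{P/k}\lesssim n^{2\tau k}$.

By Proposition 3, all the values $|\chi(ib/k)|$ are at most $n^{-1/100}$ outside an event of stretched exponentially small probability. By (a), that event contributes negligibly. Also by (a), $Z$ is bounded by a power of $N$. If $C$ is large, one of our values of $b$ therefore makes $b^kZ$ comparable to $n^{-1/100}$. For that $b$,
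$$|\chi^{(j)}(0)|\le Cn^{-(1-j/k)/100}Z^{j/k}.$$
This is (4.4) with all directions equal to $v$.

The set $\mathcal X-u$ is convex, so polarization extends the bound to arbitrary $v_1,\dots,v_j$ in that set. Finally, any $v$ with $\|v\|_\infty\le1$ equals $(v^+-u)-(v^--u)$. This proves (4.4).

For (4.5), split $v$ at distance $\sqrt s$ from $x$. The inner part has maximum $O(h_s(x-y))$ in $L^P$, so (4.4) applies to it. For the outer part, $(I_{2n})$ shows that the kernel of $D\Phi$ is $O(nh_n)$ in $L^P$. Beyond distance $\sqrt s$ we have $h_n\le C(n/s)^{(q-d)/2}h_s\le CN^{-2}h_s$, which is enough. $\square$

**Proof of Lemma 7.** Iterating the equation shows that $U_r(x)$ depends only on the values of $\zeta$ within distance $2N^2$ of $x$. Set the other values to zero. Then $\mathbb E\sum_{r,x}|\zeta/\varpi|^p\le CN^{2d+1}$, and $N^{(2d+1)/p}=O(1)$.

It thus suffices to show that $\mathcal L$ is bounded, uniformly in $N$, for the space time norm $\|\cdot/\varpi\|_{\ell^p}$. We can then choose $\delta$ so that $U\mapsto\mathcal L(aU)$ has norm at most $1/2$, and sum the Neumann series for each $\omega$.

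Let $\varpi=1$. The factor $T^\ell$ is a contraction, and we drop it. The remaining convolution has a Fourier multiplier bounded by $C|\xi|^2/(1-|\hat T(\xi)|)\le C$. By (2.1), its kernel is at most $C(1+\sqrt r+|x|)^{-d-2}$. Each space difference gains one more power, and each time difference gains two. The Calderón–Zygmund theorem for the parabolic distance [6] gives boundedness on $\ell^p$.

For the second weight (compare [16]), divide each time interval $[2^i,2^{i+1})$ into cells of spatial side $\lceil2^{i/2}\rceil$. Call two cells neighbours if their indices $i$ differ by at most one and their spatial distance is at most the larger of their sides. Each cell has boundedly many neighbours, and $\varpi$ varies by a bounded factor on their union. So the unweighted bound controls the part of $\mathcal L$ that joins neighbours.

Since $\ell\le r$, the rest of the kernel is at most $Cr^{-1-d/2}e^{-c|x-x'|/\sqrt r}$. Multiply it by $\varpi(r',x')/\varpi(r,x)$ and restrict to $2^i\le r/r'<2^{i+1}$. The row sums are then at most $C2^{-i/4}$. The column sums are at most $C2^{i(3/4+d/2)}$, because
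$$\frac{h_{r'}(x'-y)}{h_r(x-y)}\le(r/r')^{d/2}\big(1+|x-x'|/\sqrt r\big)^q.$$
As $p\ge1/\eta$, interpolation between $\ell^1$ and $\ell^\infty$ bounds the norm of this piece by $C2^{-i/8}$. This is summable. $\square$

## 5. Proof of Proposition 2

**Proof of Lemma 5.** Put $\gamma=m^{-5/8}$ and $R=R_{2m}$. First let $\rho\in[3R\gamma,1-3R\gamma]$. Let $u(x)$ be $\rho+\gamma x_j$, truncated to $[0,1]$, so that $u$ is affine for $|x|\le3R$. By (3.7) and (3.6), for $t\in\{m,2m\}$ and $|x|\le2R$,
$$\bar B_t(u)(x)=t\gamma A_t'(\rho)e_j+O(m^{1/4+\tau}).\tag{5.1}$$
Write
$$\bar S_mu-u=(T^mu-u)+\operatorname{div}\big(\bar B_m(u)-m\gamma A_m'(\rho)e_j\big).$$
For $|x|\le2R$, the first bracket is smaller than any power of $m$ and the second is $O(m^{1/4+\tau})$. Elsewhere both are $O(m)$. The bounds on $H$ and $F$ therefore give
$$\bar B_m(\bar S_mu)(0)=\bar B_m(u)(0)+O(m^{1/4+2\tau}).$$
Now use (3.5) with $s=t=m$ at the origin, insert (5.1), and divide by $2m\gamma=2m^{3/8}$. We get
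$$|A_{2m}'(\rho)-A_m'(\rho)|\lesssim m^{-1/8+2\tau}.$$
The remaining values of $\rho$ lie within $O(m^{-1/8})$ of those just treated, and (3.6) extends the bound to them. $\square$

By Proposition 1, Lemma 5 holds for all $m\ge n_*$. By (3.6), the $C^{k-1}$ norm of $A_{2m}'-A_m'$ is at most $Cm^{2\tau k}$. Interpolation bounds its $C^{10}$ norm by
$$Cm^{-\frac19(1-\frac{10}{k-1})+21\tau}\le Cm^{-1/10}.$$
Summing over the powers of two, and recalling (3.9), proves Proposition 2. $\square$

## 6. Proof of Theorem 1

Fix $t_*>0$ and put $N=\lfloor t_*L^2\rfloor$. We use the scales (4.1) and the notation (3.10). Norms are now unconditional, and constants may depend on $t_*$, $\rho_0$ and the test functions.

Equation (1.2) is uniformly parabolic with $C^{10}$ coefficients. By the classical theory [12, Chapters IV and V], it has a unique bounded classical solution. This solution takes values in $[0,1]$, and its derivatives up to parabolic order four are bounded on $[0,t_*]$. The solution $\psi$ of (1.5) has the same regularity, and $\nabla\psi$ has Gaussian decay in space.

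Put $\rho_r(x)=\rho(r/L^2,x/L)$. We claim that
$$\|u_r^*(x)-\rho_r(x)\|_P\lesssim N^{-\theta/2+\sigma},\qquad0\le r\le N.\tag{6.1}$$

For $r\le N_0$, compare $u_0$ with the constant configuration $u_0(x)$. By (2.3) and the bound on $G$,
$$|\bar S_ru_0(x)-u_0(x)|\lesssim N^\sigma N_0^{1/2}/L.$$
By Lemma 2, $T^\ell(u_r-\bar S_ru_0)=O(\ell^{-1/2}N^{1/4+2\sigma})$ in $L^P$. This proves (6.1) for these $r$.

For later times, Taylor's formula and Proposition 2 give
$$\rho_{r+1}=T\rho_r+\operatorname{div}\nabla T^\ell A(\rho_r)+O\big(L^{-2}(L^{-1}+\ell L^{-2}+m^{-1/10})\big).$$
Hence $\rho_r$ satisfies (4.3) with a remainder $O(N^{-\theta})$. By Proposition 3, $N^{-1/2}\mathcal R_r$ and $\operatorname{div}\mathcal R_r$ are also $O(N^{-\theta})$ in $L^P$. Finally, $A(u^*)-A(\rho)=a\,(u^*-\rho)$ with $|a|\le\delta$. Lemma 7 with $\varpi=1$ proves (6.1).

Put $\beta_r=\sum_{N_0\le r'<r}T^{\ell+r-1-r'}\nabla A(\rho_{r'})$. From (4.2), (3.4) and (6.1),
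$$\|T^\ell B_r-\beta_r\|_P\lesssim N^{1/2-\theta/2+\sigma},\qquad\|B_r\|_P\lesssim N^{1/2+\sigma}.\tag{6.2}$$
Since $P$ is large, Markov's inequality and the Borel–Cantelli lemma apply. Almost surely, for all large $L$, the bounds (6.1) and (6.2) hold pointwise for $r\le N$ and $|x|\le L^2$, with an extra factor $N^{\theta/8}$. As $T^\ell$ changes a test function $\varphi(\cdot/L)$ by a relative amount $C\ell/L^2$ in $\ell^1$, we obtain (1.3), uniformly for $t\le t_*$.

For (1.4), the contribution of $\kappa\nabla u$ follows from (1.3). Let $\varphi_r(x)=\varphi(r/L^2,x/L)$, and take $t_*$ beyond the support of $\varphi$. Since $W_r(u_r)=B_{r+1}-TB_r$,
$$\sum_r\langle\varphi_r,W_r(u_r)\rangle=\sum_r\langle\chi_r,B_r\rangle,\qquad\chi_r=\varphi_{r-1}-T\varphi_r.$$
Here $\|\chi_r\|_{\ell^1}\le CL^{d-2}$ and $\|(1-T^\ell)\chi_r\|_{\ell^1}\le C\ell L^{d-4}$. By (6.2), replacing $B_r$ by $\beta_r$ costs $o(L^{d+1})$. Summing by parts once more, we are left with
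$$\sum_r\langle\varphi_r,T^\ell\nabla A(\rho_r)\rangle=L^{d+1}\Big(\iint\varphi\cdot A_\infty'(\rho)\nabla\rho\,dx\,dt+o(1)\Big).$$
This is (1.4). Letting $t_*$ run through the integers finishes the proof. $\square$

## 7. Proof of Theorem 2

Keep the notation of Section 6. Let $X=\sum_x\varphi(x/L)u_N(x)$, $\psi=\psi^{t_*,\varphi}$ and $\psi_r(x)=\psi(r/L^2,x/L)$.

We show that each martingale increment $\Delta_zX$ is, to leading order, a macroscopic gradient times a stationary local variable. The increments are orthogonal, so a small *relative* error in each of them suffices. This is why no restriction on the dimension appears. A similar factorization underlies the fluctuation theory for linear elliptic homogenization in [7].

For $z=(s,y)$ write $\bar z=(s/L^2,y/L)$. For an integer $\nu$ and a constant $\varrho\in[0,1]$, define
$$M_z^\nu(\varrho)=\Delta_z\sum_{|x-y|\le5\nu}B_{s-\nu,2\nu}(\varrho)(x).$$
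This is the effect of the symbol at $z$ on the total current of a solution started from $\varrho$. It is stationary in $z$, and continuous in $\varrho$ as an element of $L^2$.

**Lemma 8.** *If $N_1\le\nu\le4N_1$ and $8N_1\le s\le N-8N_1$, then*
$$\big\|L\Delta_zX+\nabla\psi(\bar z)\cdot M_z^\nu(\rho(\bar z))\big\|_2\lesssim N^{-\theta/5}.$$
*The bound is uniform in $y$, and uniform over constant initial profiles.*

*Proof.* Take $g=g_N$, let $s'$ and $b$ be as in (3.3), and put $s_1=s+\nu$. For $a\in[0,1]$, let $u^a$ be the solution started at time $s'$ from $u_{s'}^z+a\operatorname{div}b$. Define
$$b^a=F_{s',s_1-s'}(u_{s'}^a)\,b,\qquad\Psi^a(y')=\sum_x\varphi(x/L)\,G_{s_1,N-s_1}(u_{s_1}^a)(x,y').$$
Then
$$X-X^z=\int_0^1\langle\Psi^a,\operatorname{div}b^a\rangle\,da.\tag{7.1}$$

*Step 1: the adjoint equation.* We show that
$$\|\Psi^a(y')-\psi_{s_1}(y')\|_{P/2}\lesssim N^{-\theta/2+2\sigma}.\tag{7.2}$$
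By (2.5), $u_r^a-u_r$ is the divergence of a field that is $O(N^\sigma)$ in $L^P$. So (6.1) also holds for $u^a$.

Let $v_r$ solve the equation linearized along $u^a$, with $v_{s_1}=\delta_{y'}$. It is a probability vector. For $r\ge s_1+N_0$ it satisfies (4.7), with the origin of time moved to $s_1$. By (4.6), the remainder $e_r$ in that equation has $\sum_x\|e_r(x)\|_P\lesssim N^{-2\theta}$. The field $\tilde v=v^*-e$ obeys
$$\tilde v_{r+1}=T\tilde v_r+\operatorname{div}\nabla T^\ell\big(A'(u_r^{a*})v_r^*\big).$$
Test this against $\psi_{r+1}$ and use (1.5). The terms of order $L^{-2}$ cancel, and we are left with
$$\begin{aligned}&|\langle\psi_{r+1},\tilde v_{r+1}\rangle-\langle\psi_r,\tilde v_r\rangle|\\&\qquad\le CL^{-2}\Big(L^{-1}+\ell L^{-2}+\sum_x|e_r|+\sum_x|A'(u_r^{a*})-A_\infty'(\rho_r)|\,v_r^*\Big).\end{aligned}$$
By (6.1), (2.5) and Proposition 2, the bracket is $O(N^{-\theta/2+2\sigma})$ in $L^{P/2}$.

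Now sum over $r$. At $r=N$ the pairing is $\Psi^a(y')+O(N^{-2\theta})$. At $r=s_1+N_0$ it is $\psi_{s_1}(y')+O(N^\sigma N_0^{1/2}/L)$, by (2.5). This proves (7.2).

By (2.5), $\sum_x\|\operatorname{div}b^a(x)\|_P\lesssim N^{2\sigma}N_1^{-1/2}$. So replacing $\Psi^a$ by $\psi_{s_1}$ in (7.1) costs $O(L^{-1}N^{-\theta/4+4\sigma})$. Next sum by parts and freeze the gradient at $\bar z$. This costs $O(L^{-2}N^\sigma N_1^{1/2})$. Thus, in $L^2$,
$$L(X-X^z)=-\nabla\psi(\bar z)\cdot Y+O(N^{-\theta/4+4\sigma}),\qquad Y=\int_0^1\sum_xb^a(x)\,da.\tag{7.3}$$

Put $\varrho=\rho(\bar z)$, and let $u^\varrho$ start from the constant $\varrho$ at time $s-\nu$. Define $Y^\varrho$ like $Y$, with $u^\varrho$ in place of $u$. By (3.2) and (3.3), $M_z^\nu(\varrho)=\Delta_zY^\varrho$ up to a negligible error. It remains to bound $\mathbb E[Y-Y^\varrho|\mathcal F_{s'+g}]$.

*Step 2: dependence on the configuration.* For deterministic $u\in\mathcal X$ and $|y'-y|\le Cg$, put
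$$Z(u)=\mathbb E\Big[\sum_xF_{s',s_1-s'}(u)(x,y')\,\Big|\,\mathcal F_{s'+g}\Big].$$
By (2.5), $Z=O(N^\sigma)$. With $R=N_1^{1/2}N^\eta$, we claim that
$$|Z(u)-Z(u')|\lesssim N^{4\tau}\max_{|x-y|\le3R}|u(x)-u'(x)|+N^{-1}.\tag{7.4}$$

By (2.6), $D^{k-1}Z=O(N^{d+1+2\tau k})$. Interpolate along segments in $\mathcal X$, as in Lemma 6. Since $(d+1)/(k-1)\le\tau$, we get $|DZ[v]|\lesssim N^{4\tau}\|v\|_\infty$. So it suffices to prove (7.4) when $u=u'$ within distance $3R$ of $y$.

The terms with $|x-y|>R$ contribute $O(N^{-1})$ to $Z$. For $|x-y|\le R$, regard
$$\mathbb E\big[B_{s',s_1-s'}(u)(x)-B_{s',s_1-s'}(u')(x)\,\big|\,\mathcal F_{s'+g}\big]$$
as a function of the common values of $u$ and $u'$ in the ball. It is $O(N^{-90d})$ by (2.5), and its second derivative is $O(N)$. Hence its first derivative is $O(N^{-40d})$. Since $F=T^{s_1-s'}+H\operatorname{div}$, summing over $x$ proves (7.4).

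*Step 3: local equilibrium.* By (4.8),
$$u_{s-\nu}-\varrho=(u_{s-\nu}^*-\rho_{s-\nu})+(\rho_{s-\nu}-\varrho)+\operatorname{div}\beta,\qquad|\beta|\le C\ell^{1/2}.$$
Propagate this difference to time $s-2g$, using (6.1) and the bounds on $G$ and $G\operatorname{div}$. For $|x-y|\le4R$ we get
$$\begin{aligned}\|u_{s-2g}(x)-u_{s-2g}^\varrho(x)\|_P&\lesssim N^\sigma\big(N^{-\theta/2+\sigma}+N_1^{1/2}/L\big)+N^{2\sigma}(\ell/N_1)^{1/2}\\&\lesssim N^{-\theta/4+\sigma}.\end{aligned}$$
By (a), the next $4g+1$ steps cost a factor $O(1)$, whether or not the currents near $z$ are removed. So $b$ and $u_{s'}^a$ differ from their counterparts for $u^\varrho$ by $O(N^{-\theta/4+\sigma})$ in $L^P$, within distance $3R$ of $y$. By (c) and (7.4),
$$\big\|\mathbb E[Y-Y^\varrho|\mathcal F_{s'+g}]\big\|_2\lesssim N^{-\theta/4+4\tau+\sigma}\le N^{-\theta/5}.$$
Applying $\Delta_z$ to (7.3), and using (3.2), proves the lemma. $\square$

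**The noise.** Apply Lemma 8 to the constant profile $\varrho$, with $t_*=1$, $y=0$ and $s=\lfloor N/2\rfloor$. Take $\varphi(x)=x_j\chi(x/r)$, where $\chi$ is a smooth cutoff equal to one near the origin. For a large fixed $r$, $\nabla\psi(\bar z)$ is close to $e_j$, uniformly in $\varrho$.

Given a large $\nu$, choose $L$ so that both $\nu$ and $2\nu$ lie in $[N_1,4N_1]$. Subtracting the two conclusions of the lemma, for $j=1,\dots,d$, gives
$$\sup_\varrho\|M_z^{2\nu}(\varrho)-M_z^\nu(\varrho)\|_2\lesssim\nu^{-\theta/5}.$$
Hence $M_z^\nu(\varrho)$ converges in $L^2$ along the powers of two, at this rate. The limit $M_z(\varrho)$ is stationary in $z$ and continuous in $\varrho$, and it satisfies $\Delta_zM_z=M_z$. We define
$$Q(\varrho)=\mathbb E\big[M_0(\varrho)\otimes M_0(\varrho)\big].$$

**The representation.** Return to a general profile. We claim that, in $L^2$,
$$\xi_L(t_*,\varphi)=-L^{-1-d/2}\sum_{0\le s<N}\sum_y\nabla\psi(\bar z)\cdot M_z(\rho(\bar z))+o(1).\tag{7.5}$$
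By (3.1) and orthogonality, we only have to sum the squared errors over $z$.

Consider the sites with $8N_1\le s\le N-8N_1$ and $|y|\le LN^\eta$. Use Lemma 8 with $\nu$ a power of two. Their total contribution is $O(N^{-2\theta/5})$, which tends to zero.

For the other sites we use $X-X^z=-\langle\nabla[\varphi(\cdot/L)],B_N-B_N^z\rangle$. Together with (3.2), (3.3) and (2.5), this gives
$$\|\Delta_zX\|_2\lesssim L^{-1}N^\sigma(1+|y|/L)^{d-q}.$$
So these sites contribute $O(N^{2\sigma}N_1/N)=o(1)$ to the variance of the left side of (7.5). They contribute $o(1)$ to that of the right side, by the decay of $\nabla\psi$. This proves (7.5).

**Conclusion.** By (7.5), any finite linear combination of the variables $\xi_L(t,\varphi)$ equals
$$L^{-1-d/2}\sum_zc(\bar z)\cdot M_z(\rho(\bar z))+o(1)$$
in $L^2$. Here $c$ is the corresponding combination of the fields $-1_{[0,t)}\nabla\psi^{t,\varphi}$. By orthogonality and the continuity of $M_z(\cdot)$, we may assume, with an arbitrarily small $L^2$ error, that $c$ is supported on finitely many boxes, on each of which $c$ and $\rho$ are constant.

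The sum is then finite, and its terms are martingale differences in the lexicographic order. By the ergodic theorem for $\mathbb Z^{1+d}$, the sum of their squares converges in $L^1$ to $\iint c\cdot Q(\rho)c$. Their maximum tends to zero in $L^2$, by stationarity and square integrability. Under these two conditions, the martingale central limit theorem [14] gives convergence to a centered Gaussian variable with that variance. Theorem 2 follows by the Cramér–Wold device. $\square$
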